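# Dense families of graphs contain clique differences

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Gowers's clique-difference conjecture: every family of positive density of graphs on sufficiently many vertices contains graphs $G\subset G'$ such that $G'\setminus G$ is a clique. This is the first open case of the density polynomial Hales–Jewett conjecture. It follows that Alon's clique graph-codes have density tending to zero and that every quadratic VIP system is good for measurable recurrence. We also answer the positivity question of Bergelson and Rodríguez-Martín for all countable nilpotent groups of class two, with a constant independent of the group.

## 1. Introduction

Bergelson and Rodríguez-Martín [BR] ask whether the Følner averages of $\mu(Y\cap T_g^2Y)$ have a positive limit whenever an amenable group acts on a probability space and $\mu(Y)>0$. Already for groups of class two, this concerns recurrence along a quadratic map whose range need not be finitely generated. We solve the combinatorial problem behind such recurrence.

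Let $\Omega_n$ be the set of symmetric $n\times n$ matrices with entries in $\{0,1\}$, that is, graphs with loops allowed. Let $K_\alpha$ be the indicator of $\alpha\times\alpha$. Matrices are added over $\mathbb Z$.

**Theorem 1.** For every $\delta>0$ and all sufficiently large $n$, every subset of $\Omega_n$ of density at least $\delta$ contains a pair $x,\ x+K_\alpha$ with $\alpha\neq\varnothing$.

**Corollary 2.** Let $\delta>0$ and let $n$ be sufficiently large.

1. Every family of loopless graphs on $[n]$ of density at least $\delta$ contains $G\subsetneq G'$ such that $G'\setminus G$ is a clique.
2. Every family of subsets of $[n]^2$ of density at least $\delta$ contains $A\subsetneq A'$ with $A'\setminus A=\alpha\times\alpha$ for some $\alpha$.

**Corollary 3.** For every $\delta>0$ there are $n$ and $c>0$ such that the following hold whenever $\mu(Y)\ge\delta$.

1. If $T_{ij}$, $i\le j\le n$, are commuting invertible measure-preserving maps, then some nonempty $\alpha\subseteq[n]$ satisfies $\mu\big(Y\cap\prod_{i\le j\in\alpha}T_{ij}Y\big)\ge c$.
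2. For every action of a countable nilpotent group of class two and every left Følner sequence $(F_N)$,
$$\lim_N\mathbb E_{g\in F_N}\,\mu(Y\cap T_g^2Y)\ge c.$$

By [BR], part 2 implies that if $A$ is a subset of such a group with $d_l^*(A)\ge\delta$, then $AA^{-1}\supseteq BB$ for some $B$ of upper density at least $c$ along $(F_N)$. Part 1 covers all VIP systems of degree two. In particular, it settles the quadratic case of the question whether polynomial images of $\mathrm{IP}_0$-sets are sets of recurrence [Fa, Question 5.2].

**Previous results.** Bergelson [Be] proposed the density polynomial Hales–Jewett conjecture. Its colouring version is due to Bergelson and Leibman [BL], and its linear case to Furstenberg and Katznelson [FK]. Gowers [Go] singled out Corollary 2 as the first unknown case. Theorem 1 and Corollary 2 solve Problems 1.6–1.8 of [DDT]. The following partial results were known.

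- Alon [Al] solved the symmetric-difference version for linear families.
- Zelada [Ze] proved the symmetric-difference version of Corollary 2(2) for $\delta\ge15/32$. He also showed that the Khintchine bound $\mu(Y)^2-\varepsilon$ fails for quadratic VIP systems.
- De Rancourt, Dodos and Tyros [DDT] proved that extremal counterexamples to Theorem 1 would be Gowers uniform.
- Alweiss [Aw] ruled out a Sperner-type proof.
- Bergelson, Furstenberg and McCutcheon [BFM] proved recurrence along integer polynomials of infinite IP-sets.
- Positivity of the square averages is proved in [BR] for finitely generated nilpotent groups, with a constant depending on the group, and for certain semidirect products and matrix groups. That paper also reports a partial answer by X. Luo.

Our proof gives no bound on $n$. We do not treat higher degrees, larger alphabets, or general amenable groups.

**Method.** A counterexample yields a stationary random set. From it we extract a nonzero superposition of characters of bounded rank, called a *field* (§7). If the counterexample is chosen extremally, no selection of subcubes can lower the rank of this field (§8). We show that a field with this property must vanish (§6). There are three basic cases: linear relations (§3), Poisson processes (§5) and Gaussian fields (§6).

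The use of stationarity follows [FK]. The moment calculations are inspired by work on the Clifford commutant [GNW, BiL], and Lemma 10 uses ideas from [CFS, BH].

Besides elementary facts, we use three results.

- **(T1)** An infinite random sequence whose law is unchanged by deleting terms is conditionally i.i.d. (de Finetti, Ryll-Nardzewski; see [Ka]).
- **(T2)** A symmetric exchangeable array has the law of an array with entries $F(\xi,\xi_i,\xi_j,\xi_{ij})$ off the diagonal and $F'(\xi,\xi_i)$ on it, where the $\xi$'s are independent and uniform (Aldous, Hoover; see [Ka]).
- **(T3)** Suppose a finite set $S$ in an abelian group of bounded exponent has additive energy $\#\{z_1+z_2=z_3+z_4\}\ge c|S|^3$. Then some coset of size $O(|S|)$ contains $\gg|S|$ elements of $S$ (Balog–Szemerédi, Ruzsa; see [TV]).

In §§2–8, groups are finite and abelian unless otherwise indicated. We write $\mathbb T=\mathbb R/\mathbb Z$ and $e(t)=e^{2\pi it}$. A vector in $D^n$ *generates* if its coordinates generate $D$.

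## 2. Systems

Fix a group $G$ and put $Q_n=\Omega_n\times G^n$. An *embedding* $Q_k\to Q_n$ is a map
$$\iota(x,\ell)=(x_0+JxJ^{\mathsf T},\ \ell_0+J\ell).$$
Here the columns of $J$ are the indicators of disjoint nonempty blocks $\alpha_1,\dots,\alpha_k$, the graph $x_0$ vanishes on $(\bigcup\alpha_i)^2$, and $\ell_0$ is arbitrary.

The embedding is *ordered* if $\min\alpha_1<\dots<\min\alpha_k$. Ordered embeddings are composed of three operations: translating $\ell$; *deleting* a vertex, by freezing its edges, loop and coordinate; and *merging* a vertex into an earlier one.

A *structure at level $n$* is a countable list of components of the following kinds. Each can be pulled back along embeddings.

- A **function** $Q_n\to\mathbb C$. It is pulled back by composition.
- A **particle set**. Given a quotient map $\ell\mapsto\bar\ell$ from $G$ to $D$ and an element $\kappa\in D$, this is a finite multiset $S\subseteq D^n\times D^n$. A particle $(s,u)$ has *position* $s$ and *label* $u$. It is *present* at $(x,\ell)$ if
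$$s=\bar\ell+xu+\kappa\operatorname{diag}x.$$
In the pull-back, the labels present at $p$ are the vectors $J^{\mathsf T}u$ with $u$ present at $\iota(p)$.
- A **relation**, meaning a subgroup $L\le D^n\times D^n$. Put $L_x=\{(s-xu,u):(s,u)\in L\}$. The pull-back $L'$ is given by $L'_x=\{(h,J^{\mathsf T}u):(Jh,u)\in L_{\iota x}\}$.

The *value* of a structure at a point is its pull-back to level zero. It lists the function values and particle counts at that point.

A **system** is a sequence of random structures $\Psi_n$ such that $\iota^*\Psi_n$ has the law of $\Psi_k$ for every ordered embedding $\iota:Q_k\to Q_n$. We realise the levels on one probability space, as restrictions of one another with frozen values zero. The law of $\Psi_0$ is the *point law*. Moments of functions and counts refer to this law.

A system $\Psi'$ is **subordinate** to $\Psi$ if it has the same point law and, at every level, the support of its law is contained in that of $\Psi$. Subordination is transitive and preserves all closed conditions that hold almost surely. The systems subordinate to a given one form a weakly compact set, because the point law gives tightness at every level.

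**Lemma 4.** Let $\Phi_n$, for infinitely many $n$, be random structures whose values at an independent uniform point are tight. There is a system with the following properties.

1. Its point law is a subsequential limit of the laws of those values.
2. It satisfies every closed condition that holds for the $\Phi_n$ and is preserved by ordered pull-backs.
3. Components that already formed a system keep their joint law.

*Proof.* Fix block sizes $s=(s_1,\dots,s_k)$, and choose the blocks, $x_0$ and $\ell_0$ uniformly. Planting a fixed pattern on a random bounded set of vertices changes the uniform distribution on graphs by $o(1)$ in total variation. Indeed, its density is a normalised count of copies of the pattern, and disjoint copies are independent.

Thus every $\iota(p)$ is asymptotically uniform. Along a subsequence, the laws of $\iota^*\Phi_n$ converge for all $s$ to translation-invariant laws with a common point law. Merging block $j$ into block $i$ replaces $s_i$ by $s_i+s_j$ and removes $s_j$. By the planting estimate, deleting block $j$ simply removes $s_j$, whatever values are frozen.

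Take a Banach limit in $s_1$, then in $s_2$, and so on. Shift invariance makes the result a system. In this iterated limit the embedding is ordered with probability one, which gives properties 2 and 3. ∎

To *adjoin* components to a system means to define them at each level and apply Lemma 4.

### Selecting subcubes

Fix a system and an integer $k$. Divide $\mathbb N$ into consecutive *clusters* of $k$ vertices. Give cluster $a$ an independent uniform point $p_a\in Q_k$, and put no edges between clusters. Call $a$ a $\tau$-cluster if the graph of $p_a$ is $\tau$.

By Kolmogorov's theorem there are structures $\Psi^I$, indexed by finite sets $I$ of clusters, with two properties:

- $\Psi^I$ has the law of $\Psi_{k|I|}$ and is independent of $(p_a)_{a\in I}$.
- If $I'\subseteq I$, then $\Psi^{I'}$ is obtained from $\Psi^I$ by freezing each omitted cluster at its point.

The law of this *cluster array* is unchanged by omitting clusters.

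Let $\mathcal T_I$ consist of the events determined by $I$ and the later clusters that are invariant under omitting later clusters. Put $\mathcal T=\mathcal T_\varnothing$. By (T1), the data of $I\cup\{b\}$ for $b>\max I$, including any $\mathcal T_{I\cup\{b\}}$-measurable statistic, are i.i.d. given $\mathcal T_I$. Hence conditional expectations are iterated limiting frequencies over later clusters. Almost surely, an outcome of a finite-valued statistic that occurs at all has positive frequency.

We can change $p_1$ while keeping the other points and all $\Psi^I$ with $1\in I$. Applying a fixed permutation of $Q_k$ to $p_1$ in this way preserves the law of the array. A **weight** is a random variable $W\ge0$ that is unaffected by changing $p_1$ and satisfies $\mathbb E[W\mid\mathcal T]=1$.

**Lemma 5.** Suppose a weight is given for each $k$. Applying Lemma 4 to the weighted laws of $\Psi^{\{1\}}$ produces a subordinate system.

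*Proof.* Weighting does not enlarge the support. After weighting, $p_1$ is still uniform and independent of $\Psi^{\{1\}}$. The value of $\Psi^{\{1\}}$ at $p_1$ is $\Psi^\varnothing$. This is $\mathcal T$-measurable, so its law is unchanged. ∎

## 3. Flattening a relation

Let $\operatorname{pr}$ denote the first projection, and put
$$i(L)=[D^n:\operatorname{pr}L]\cdot|\{u:(0,u)\in L\}|.$$
This quantity does not increase under pull-back: $i(L'_x)\le i(L_{\iota x})$.

**Proposition 6.** Suppose a system contains a relation for which the variables $i(L_x)$, over all levels and all $x$, are tight. Then in some subordinate system $L=D^n\times\{0\}$ at every level.

*Proof.* Let $N$ be the exponent of $D$. We construct a weight for each $k$.

In the cluster array, evaluate the relations at the current graph. Their limit is a group $\mathbf L$ of pairs $(h,u)$ with $h$ finitely supported. Let $V$ be the group of finitely supported integer vectors $v$ such that $dv\in\operatorname{pr}\mathbf L$ for all $d\in D$, and $v\cdot u=0$ whenever $(0,u)\in\mathbf L$. Almost surely $V$ has finite index. Define a bi-additive map $R:V\times V\to\operatorname{End}(D)$ by
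$$R(v',v)d=v'\cdot u\qquad\text{when }(dv,u)\in\mathbf L.$$

Identify vertices with unit vectors. A cluster is *regular* if its vertices lie in $V$, and *flat* if also $R$ vanishes on it. Flatness means that its relation is $D^k\times\{0\}$, so it does not depend on the cluster's own point.

Suppose cluster 1 is flat and its graph changes by an integer matrix $w$. Then $\mathbf L$ becomes $\{(h-wu,u)\}$. For each $u$, flatness supplies $(wu,u^*)\in\mathbf L$ with $u^*$ zero on cluster 1. Adding this element to $(dv,u)$ shows that $(dv,u+u^*)$ lies in the new relation. The elements $(0,u)$ are unchanged. Consequently $V$ is unchanged, and
$$R'(v',v)=R(v',v)+\sum_{i,j\le k}w_{ij}R(v',i)R(j,v).\tag{1}$$

For regular clusters $a<b$, the *mark* $m(a,b)$ lists $R(i,j)$ and $R(j,i)$ for $i\in a$, $j\in b$. Let $\Gamma_\tau(a)$ be the group generated by $m(a,b)$ over later regular $\tau$-clusters $b$. Call a flat cluster *minimal* if $\sum_\tau|\Gamma_\tau(a)|$ is least among flat clusters.

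**Step 1: merging.** After a finite set $I$ of clusters we may insert copies of a graph $\tau$, with arbitrary edges between the copies and none to the clusters. This is possible on an extended probability space, because deleting the copies restores the original law.

Use the edges of the blow-up of $\tau$. Then any nonempty set of copies can be merged, or *summed*, to give another copy. Jointly with $I$ and the later clusters, each such sum has the law of an ordinary $\tau$-cluster.

Among sufficiently many regular copies, Ramsey's theorem gives $2N$ on which the matrix of $R$ between two copies depends only on their relative order, including equality. Their sum is flat, since $N$ divides both $2N$ and $\binom{2N}2$. We obtain the following principle.

> **(M)** Suppose a positive frequency of later clusters are regular and have property $P$, and every flat sum of $2N$ such copies has property $P'$. Then a positive frequency of later clusters are flat and have property $P'$.

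Indeed, if the first frequency is $p>0$ among $\tau$-clusters, then at least a proportion $p/2$ of the inserted copies are regular and have $P$, with conditional probability at least $p/2$. So some sum is flat and has $P'$ with positive conditional probability.

Flat clusters exist almost surely. To see this, first sum groups of $N$ copies that are congruent modulo $V$, obtaining regular copies, and then apply Ramsey's theorem. By tightness, this succeeds with probability tending to one as more copies are inserted.

**Step 2: a dichotomy.** Fix regular clusters $a<a'$ and a character $\chi$ of the group of marks. Put
$$\xi(b)=1_{b\text{ regular}}\ \chi\big(m(a,b)-m(a',b)\big).$$
We claim that the mean $\rho$ of $\xi$ over later $\tau$-clusters is zero unless $\xi=1$ on all the regular ones.

Viewed on $k$-tuples of integer vectors, $\xi$ is a character of $V^k$ extended by zero. It is therefore the average of its finitely many extensions $\tilde\xi$ to characters.

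Insert $t$ copies $Y_1,\dots,Y_t$ of $\tau$. The quantity $\mathbb E[\xi(\sum Y_j)\mid\mathcal T_{\{a,a'\}}]$ does not depend on the edges between the copies. To prove this, insert $t$ large groups of copies, with fixed quasirandom edges between the groups. For each $\tilde\xi$, the mean of $\prod_j\tilde\xi(Y_j)$ over transversals with any prescribed edge pattern is within $o(1)$ of its mean over all transversals. Average over $\tilde\xi$ and take conditional expectations.

Comparing the blow-up edges with no edges gives
$$\rho=\mathbb E_{\tilde\xi}\,z(\tilde\xi)^t\qquad(t\ge1).$$
Here $z(\tilde\xi)$ is the limiting mean over $\tau$-clusters, along a subsequence on which these finitely many means converge. If $\rho\ne0$, averaging over $t$ shows that some $z(\tilde\xi)$ equals 1. Thus the regular $\tau$-clusters with $\xi\neq1$ have frequency zero, which proves the claim.

**Step 3: independence.** Suppose cluster 1 is minimal. Condition on $\mathcal T_{\{1\}}$ and on later clusters $b_1<\dots<b_t$ being regular with graphs $\tau_1,\dots,\tau_t$. We claim that the marks $m(1,b_j)$ are uniform on $\prod_j\Gamma_{\tau_j}(1)$ and independent of the matrix of $R$ on $b_1\cup\dots\cup b_t$.

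First let $a<a'$ be minimal with the same groups $\Gamma$, and let $\chi$ be nontrivial on $\Gamma_\tau$. The exceptional case of Step 2 cannot occur. Otherwise it would occur for a positive frequency of $a'$. Then (M) would give a flat cluster whose groups are contained in those of $a$ and whose $\tau$-group lies in $\ker\chi$, contradicting minimality.

Now fix groups $\Gamma$ and characters $\chi_j$, at least one of which is nontrivial on $\Gamma_{\tau_j}$. Let $\Phi_a$ be a bounded $\mathcal T_{\{a\}}$-measurable statistic, supported on minimal clusters with groups $\Gamma$. By the preceding paragraph and conditional independence of the $b_j$, the variables
$$\Phi_a\prod_j 1_{b_j\text{ a regular }\tau_j\text{-cluster}}\ \chi_j(m(a,b_j)),\qquad a<b_1,$$
are pairwise orthogonal. Their inner products with a fixed function of the data of $b_1,\dots,b_t$ are all equal. Since $b_1$ can be arbitrarily large, these inner products vanish. Fourier inversion proves the claim.

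**Step 4: the weight.** Change $p_1$, where cluster 1 is flat. By (1), the marks $m(1,b)$ are unchanged. By (M), there are later minimal clusters $a$ with $m(1,a)=0$. By (1), these remain flat and keep their marks. So the least value of $\sum_\tau|\Gamma_\tau|$ cannot increase. By symmetry it is unchanged, and hence so is the minimality of cluster 1.

Suppose cluster 1 is minimal. Let $\theta$ be the conditional subprobability law, given $\mathcal T$, of the matrix of $R$ on $t$ later clusters that are regular with prescribed graphs. By (1) and Step 3, the new law is $\theta'=\theta*\pi$, where $\pi$ is a probability measure with $\pi(0)>0$. Interchanging the two arrays gives $\|\theta\|_2\le\|\theta'\|_2$. Strict convexity now forces $\theta'=\theta$.

These laws determine the frequency $\zeta>0$ of minimal clusters. Therefore $W=\zeta^{-1}1_{\{1\text{ is minimal}\}}$ is a weight. Apply Lemma 5. ∎

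## 4. Fields and their moments

A *quadratic group* is a group $E$ with a map $\mathfrak q:E\to\mathbb T$ for which $b(y,z)=\mathfrak q(y+z)-\mathfrak q(y)-\mathfrak q(z)$ is bi-additive. It is *nondegenerate* if $b$ is. Orthogonal complements refer to $b$, which we extend to $E^n$ by summation. For $y\in E^n$ put
$$\chi_y(x)=e\Big(\sum_i x_{ii}\mathfrak q(y_i)+\sum_{i<j}x_{ij}b(y_i,y_j)\Big).$$
Then
$$\chi_y(x_0+JxJ^{\mathsf T})=\chi_y(x_0)\chi_{J^{\mathsf T}y}(x),\qquad \chi_{y+z}(x)=\chi_y(x)\chi_z(x)e(b(z,xy)).\tag{2}$$

For nondegenerate $E$, a **field of type $E$** is a function on $\Omega_n\times E^n$ of the form
$$\psi(x,\ell)=\sum_{y\in E^n}a(y)\chi_y(x)e(b(y,\ell)).$$
Pull-backs of fields are fields. The conjugate of a field has type $(E,-\mathfrak q)$.

For a field or particle set in a system, with all moments finite, define
$$\sigma^2=\lim_n\mathbb E_{\ell\in E^n}|\psi(0,\ell)|^2,\qquad \eta=\lim_n|S_n|/|D|^n.$$
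These limits exist by the ergodic theorem. They are unchanged by translation, deletion and merging. Indeed, each is the average over $\ell_0$ of its pulled-back versions, which all have its law, so strict convexity forces equality.

The next lemma identifies moments. The *Wiener norm* of a function is the sum of the moduli of its Fourier coefficients.

**Lemma 7.** Let $M$ be a deterministic field of type $A$ at every level, invariant under ordered embeddings with $\ell_0=0$. Write $M(w)=M(0,w)$ for a word $w$ over $A$. Suppose $M(w)$ is unchanged by adding an element of a subgroup $A_0$ to any letter. Suppose also that certain subgroups $H=H^\perp$ are designated *standard*, and that
$$\mathbb E_{h\in H^n}M(wh)\to0\quad\text{for every word }w\text{ and nonstandard }H\supseteq A_0+H^\perp.\tag{V}$$
Then every word on which $M$ is nonzero extends to a word $w$, with letter set $\Sigma\ni0$, such that $M(w)\ne0$ and
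$$M(ww')=M(w)\prod_j1_\Sigma(w'_j)\quad\text{for all }w'.\tag{3}$$
Moreover, the group $Z=\{z:z+\Sigma=\Sigma\}$ has these properties.

1. $Z$ is standard, and no subgroup contained in $\Sigma$ properly contains $Z$.
2. If $B\le A$ and the functions $w'\mapsto M(ww')$ on $B^n$ have bounded Wiener norms, then $\Sigma\cap B\subseteq Z$.
3. If $\Sigma=Z$, then $\mathfrak q$ vanishes on $Z$.

*Proof.* Append a zero, and then choose an extension with $M(w)\ne0$ and maximal letter set. Merging repeated letters gives (3).

Expand $1_\Sigma=\sum_yc(y)e(b(y,\cdot))$. Append $t$ vertices with arbitrary letters, and then one vertex with letter zero that is joined to those $t$. Deleting this last vertex does not change $M$. Comparing Fourier coefficients gives
$$c(y_1)\cdots c(y_t)\,1_\Sigma(y_1+\dots+y_t)=c(y_1)\cdots c(y_t).$$
The support of $c$ generates $Z^\perp$, so $Z+Z^\perp\subseteq\Sigma$. Also $A_0\subseteq Z$. By (3) and (V), $Z+Z^\perp$ is standard. It therefore equals its orthogonal complement $Z\cap Z^\perp$, and hence equals $Z$. A larger subgroup inside $\Sigma$ would violate (V). This proves property 1.

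In property 2, equation (3) forces $1_{\Sigma\cap B}$ to have Wiener norm at most 1. Its value at zero is 1, so it is positive definite and $\Sigma\cap B$ is a subgroup. Apply property 1 to $Z+(\Sigma\cap B)$.

Finally, append and delete a looped vertex with letter zero. This gives $\sum_yc(y)e(\mathfrak q(y))=1$. When $\Sigma=Z=Z^\perp$, the function $c$ is the uniform measure on $Z$, which proves property 3. ∎

If $H=H^\perp$ and $\mathfrak q|_H=0$, then $1_{H^n}(w)$ is itself an invariant field, independent of $x$. Its average over $(H')^n$ tends to zero for every other subgroup $H'\supseteq(H')^\perp$. The Poisson and Gaussian moments below are sums of such fields.

## 5. Particle sets

**Proposition 8.** Suppose a system contains a particle set over $D\ne0$ whose count has all moments. Then in some subordinate system no label generates $D$.

*Proof.* We use induction on $|D|$. The supremum over levels of the expected number of generating labels at a point is lower semicontinuous. Pass to a subordinate system that minimises it, and suppose the minimum is positive.

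As the level grows, labels extend to sequences in $D^{\mathbb N}$. At each point, let $S^*$ contain one copy of each generating label, and let $S^0$ contain the nongenerating labels. Under a deletion or merge, the numbers of generating labels and of distinct generating labels cannot increase. Their laws are unchanged, so the numbers are unchanged. Thus $S^*$ and $S^0$ may be included in the system. Write $\nu$ for the count of $S^*$. Minimality gives:

> **(†)** It is impossible to adjoin $S^1\subseteq S^*$ with positive mean count and pass to a subordinate system in which no label of $S^1$ generates.

**Step 1: $S^*$ is spread out.** We prove two statements.

(a) Let $0\ne C\ne D$ be a subgroup and $\varepsilon>0$. Call a coset of $C^{2n}$ *heavy* if it contains at least $\varepsilon|C|^n$ particles of $S_n^*$. The expected number of particles in heavy cosets is $o(|D|^n)$.

(b) The set underlying $S_n^*$ has additive energy $o(|D|^{3n})$ in probability.

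The heavy cosets form a particle set over $D/C$. Its count is at most $\varepsilon^{-1}$ times an average of $\nu$, so its moments are bounded. If (a) fails, adjoin this set and the particles above it. The induction hypothesis contradicts (†).

If (b) fails, then along a subsequence and with probability bounded below, (T3) gives a subgroup $L$ of size $O(|D|^n)$ with a coset containing $\gg|D|^n$ particles. Let $S^1$ consist of these particles. Off that event put $S^1=\varnothing$ and $L=D^n\times\{0\}$.

For each $x$, the particles of $S^1$ are present only when $\bar\ell$ lies in one coset of $\operatorname{pr}L_x$. Cauchy–Schwarz gives
$$[D^n:\operatorname{pr}L_x]=O\big(1+\mathbb E_\ell\,\nu(x,\ell)^2\big).$$
Since $|L|=O(|D|^n)$, the variables $i(L_x)$ are tight. Adjoin $S^1$ and $L$, with the condition $S^1-S^1\subseteq L$, and apply Proposition 6. At each level all particles of $S^1$ now share a label $u$; take $u=0$ if there are none. Adjoin the relation $D^n\times\langle u\rangle$ and apply Proposition 6 again. The labels become zero, contradicting (†).

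**Step 2: the moment field.** Define
$$\phi(x;\ell,\xi)=\sum_{u\in S^*\text{ present at }(x,\ell)}e(\xi\cdot u),\qquad \ell\in D^n,\ \xi\in\widehat D^n.$$
This is a field of type $D\times\widehat D$, with $\mathfrak q(u,\xi)=\xi(u+\kappa)$. Let $\eta$ be the intensity of $S^*$, as in §4, and let $\Phi$ be bounded. On $A=(D\times\widehat D)^t$ put
$$M=\mathbb E\big[\Phi(\eta)\,\phi^{\otimes t}\big],\qquad M_0=\sum_\pi\mathbb E\big[\Phi(\eta)\eta^{|\pi|}\big]1_{H_\pi^n}.$$
Here $\pi$ ranges over partitions of $[t]$. The group $H_\pi$ consists of tuples whose $D$-coordinates are constant, and whose $\widehat D$-coordinates sum to zero, on each class of $\pi$. These are the standard subgroups. Let $A_0$ be the diagonal copy of $D$. Condition (V) holds for $M_0$, and we verify it for $M$.

Let $H\supseteq A_0+H^\perp$. Let $H_1\le D^t$ be its projection, and let $U\le D^t$ be the annihilator of $H\cap\widehat D^t$. Then $U\subseteq H_1$. Let $\pi$ group together the coordinates that agree on $H_1$, so that $H_1\le D^\pi$.

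After the word $w$ is fixed, each factor of $M(wh)$ is a weighted sum over a copy of $S_n^*$. By Hölder's inequality and (a), at arbitrarily small cost we may discard heavy cosets and positions with more than a large constant number of particles. The average over $H^n$ then becomes the expectation of a bounded quantity of the form
$$|H_1|^{-n}\sum_{s\in H_1^n,\ u\in U^n}e(\beta(s,u))\prod_{B\in\pi}c_B(s_B,u_B).\tag{4}$$
Here $\beta(s,u)=\xi\cdot u$ for any $(s,\xi)\in H^n$. Each $c_B$ is bounded. Its support has size $O(|D|^n)$, has energy $o(|D|^{3n})$ in probability, and meets each coset of $C^{2n}$ in $o(|C|^n)$ points for $0\ne C\ne D$. Write $z_B=(s_B,u_B)$. We show that (4) tends to zero in probability if $H$ is nonstandard.

*Case $H_1\ne D^\pi$.* Order the classes. Let $C_B$ be the group of $B$-coordinates of elements of $H_1$ that vanish in all earlier classes. Then $|H_1|=\prod|C_B|$. Given the earlier particles, $z_B$ has $O(|C_B|^n)$ choices, and $o(|C_B|^n)$ choices if $C_B\ne0,D$.

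We may therefore assume that the first $C_B\ne D$ is zero. Then $z_B=\sum_{B'<B}\varphi_{B'}z_{B'}$ for endomorphisms summing to the identity. At least two of them are nonzero, by the definition of $\pi$.

If some $\varphi_{B'}$ is nonzero and noninvertible, fix the other earlier particles. There are $o(|\operatorname{im}\varphi_{B'}|^n)$ choices of $z_B$, and then $o(|\ker\varphi_{B'}|^n)$ choices of $z_{B'}$. Otherwise two coefficients are invertible. With the other earlier particles fixed, Cauchy–Schwarz and the energy bound leave $o(|D|^{2n})$ choices for these two. In either case (4) is $o(1)$.

*Case $U\ne H_1=D^\pi$.* Some label $u_B$ is determined by the others modulo a proper subgroup $C$. This leaves $o(|D|^n)$ choices of $z_B$. For $C\ne0$ use the coset bound. For $C=0$, note that $m$ particles with one label have energy at least $m^4/|D|^n$.

*Case $U=H_1=D^\pi$.* Now $H=H^\perp$, so $\beta$ is skew-symmetric. It is nonzero because $H\ne H_\pi$, and it vanishes when $s$ is diagonal. Hence it has a nonzero block $\beta'$ between two distinct classes. Fixing the other particles, it suffices to prove
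$$\sum c(s,u)c'(s',u')\,e\big(\beta'(s,u')-\beta'(u,s')\big)=o(|D|^{2n}).$$
The two kernels of $\beta'$ have the same size, say $d<|D|$. If $d>1$, push $c$ and $c'$ to the corresponding quotients. Their squared $\ell^2$-norms are $o(|D|^nd^n)$, and Parseval supplies a factor $(|D|/d)^n$. If $d=1$, Hölder's inequality with counting measure bounds the sum by
$$\|c\|_{4/3}\|\widehat{c'}\|_4=O(|D|^{3n/4})\,o(|D|^{5n/4}).$$
This proves (V).

**Step 3: $S^*$ is Poisson.** First, distinct particles cannot have labels that agree beyond some coordinate. For particles at the same position this follows from the construction of $S^*$.

Suppose it happens with positive probability at different positions. Take $t=2$ and $\Phi=1$. Let $H_=$ correspond to the one-class partition, and put $B=\{((0,0),(d,0)):d\in D\}$. Averaging over $H_=^n$ detects equality of labels on $n$ further coordinates. Hence $M$ is nonzero on a word containing all letters of $H_=$ and a nonzero letter of $B$.

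Apply Lemma 7. Since $Z+H_=\subseteq\Sigma$, we have $Z=H_=$. After averaging over $Z^n$, the function $M(ww')$ on $B^n$ is an expected sum, over labels, of cross-correlations. By Cauchy–Schwarz its Wiener norm is at most $\mathbb E\nu^2$. Thus $\Sigma\cap B\subseteq H_=$, a contradiction.

Now suppose $M-M_0\ne0$, and apply Lemma 7 to this difference. Then $Z=H_\pi$ for some $\pi$, and
$$0\ne(M-M_0)(w)=\lim_n\mathbb E_{h\in H_\pi^n}(M-M_0)(wh).\tag{5}$$
In this limit, only tuples that use a single particle within each class of $\pi$ contribute to $M$. So the positions in $w$ must be constant on each class, since otherwise both terms vanish. Thus $\Sigma\subseteq Z+\widehat D^t$.

The Wiener norm in the $\widehat D^t$ variables is $O(1+\mathbb E\nu^t)$, so $\Sigma=Z$. But then both terms on the right of (5) tend to $\mathbb E[\Phi(\eta)\eta^{|\pi|}]$. This contradiction proves $M=M_0$.

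Poisson laws are determined by their moments. Therefore, given $\eta$, the positions carry independent Poisson$(\eta)$ numbers of particles with independent uniform labels. The same holds at every $x$, because $(s,u)\mapsto(s-xu-\kappa\operatorname{diag}x,u)$ is a bijection.

**Step 4: removing the labels.** In the cluster array put
$$W_a=\prod_{(s,u)}|D|^k1_{u=0},$$
where the product is over the particles of $S^*$ in $\Psi^{\{a\}}$. Given $\eta$ and the count at the current point, the $W_a$ are i.i.d. with mean 1. The law of large numbers gives $\mathbb E[W_1\mid\mathcal T]=1$, so $W_1$ is a weight. Lemma 5 makes all labels of $S^*$ zero, contradicting (†). ∎

## 6. Null fields vanish

Let $\mathcal L_r(n)$ be the span of all $\chi_y$ arising from quadratic groups of order less than $r$, including degenerate ones. There are finitely many such groups up to isomorphism. Let $P_{r,n}$ be the orthogonal projection onto this span in $L^2(\Omega_n)$, with uniform probability measure. By (2), these spaces are preserved by pull-back.

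The *slice* of a system is obtained by keeping its function components and setting $\ell=0$. Call a square-integrable function component $\psi$ **$r$-null** if
$$\mathbb E\|P_{r,n}\psi\|^2\to0$$
in every system subordinate to the slice.

This quantity is nonincreasing in $n$ and continuous on the compact set of those systems. By Dini's theorem it is bounded uniformly by some $\varepsilon_n\to0$. Nullity is preserved by adjoining components, passing to subordinate systems, complex conjugation, linear combinations and $L^2$-limits.

**Proposition 9.** Let $E$ be nondegenerate of order $r>1$. An $r$-null field $\psi$ of type $E$ with all moments is zero.

*Proof.* We use induction on $r$. The part of $\psi$ with nongenerating frequencies belongs to $\mathcal L_r(n)$ for each $\ell$. Taking its inner product with $\psi$ and averaging over $\ell$ gives
$$\mathbb E\sum_{y\text{ nongenerating}}|a(y)|^2\le\varepsilon_n.\tag{6}$$

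**Step 1: using particle sets.** Let $\Theta_n$ be random fields of a fixed type $G$, with bounded moments of every order at a random point. For a subgroup $I\ne0$, put $D=G/I^\perp$. Let $\Theta_u$ be the part whose frequencies reduce to $u\in D^n$. We use two particle sets.

(A) Take $D^n\times\{u^*\}$, where $u^*$ maximises $\|\Theta_u\|$.

(B) If $I\subseteq I^\perp$, put
$$\mu(x,\ell,u)=\mathbb E_{h\in(I^\perp)^n}|\Theta_u(x,\ell+h)|^2,$$
and declare $u$ present when $\mu\ge\varepsilon$. By (2), this is a particle set, with $\kappa$ determined by $\mathfrak q|_I=b(\cdot,\kappa)$. Its count is at most $\varepsilon^{-1}\sum_u\mu$, whose moments are bounded.

Put $\phi=\sum_{u\text{ present}}\Theta_u$. Then $\mathbb E\,\Theta\bar\phi=\mathbb E|\phi|^2$. In (A) this is $\mathbb E\max_u\|\Theta_u\|^2$. In (B), for a suitable $\varepsilon$, it is bounded below along a subsequence unless $\mathbb E\sum_u\mu^2\to0$.

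Suppose it is bounded below. Adjoin $\phi$ and the particle set, and apply Proposition 8. On every $I^n$-coset, $\phi$ is a combination of the characters whose labels are present. This condition is closed and preserved by pull-back. The correlation with $\Theta$ also survives, by uniform integrability. Hence, in the resulting system, the expected Fourier mass of $\Theta$ on frequencies that do not generate $D$ is bounded below at every level.

For $\Theta=\psi$ this would contradict (6). Therefore
$$\mathbb E\max_u\|\psi_u\|^2\to0\quad(I\ne0),\qquad \mathbb E\sum_u\mu^2\to0\quad(0\ne I\subseteq I^\perp).\tag{7}$$
These conclusions hold for every field satisfying the hypotheses of the proposition.

Next take $\Theta(x,\ell,\ell')=\psi(x,\ell)\overline{\psi(x,\ell')}$, keeping both copies of the system as components. Let $I$ be the diagonal of $E\times E$. Then $\mathbb E\sum_u\mu^2=\mathbb E\|\psi(0,\cdot)\|_{U^3}^8$, where $U^3$ is the Gowers norm.

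If this does not tend to zero, (B) produces two null fields whose coefficients $a_1,a_2$ satisfy
$$\mathbb E\sum_{y-y'\text{ nongenerating}}|a_1(y)|^2|a_2(y')|^2\gg1.$$
This contradicts the first part of (7), since every proper subgroup of $E$ has the form $I^\perp$ with $I\ne0$. Thus
$$\|\psi(0,\cdot)\|_{U^3}\to0\quad\text{in probability.}\tag{8}$$

**Step 2: box norms.** For $0\ne C\ne E$ define
$$\|F\|_C^4=\mathbb E_{\ell\in E^n,\ h\in C^n,\ h'\in(C^\perp)^n}\,F(\ell)\overline{F(\ell+h)}\,\overline{F(\ell+h')}F(\ell+h+h').$$
We claim that
$$\|\psi(0,\cdot)\|_C\to0\quad\text{in probability.}\tag{9}$$

If $I=C\cap C^\perp\ne0$, orthogonality along $I^n$ and Cauchy–Schwarz give
$$\|\psi\|_C^4=\sum_u\|\psi_u\|_C^4\le\mathbb E_\ell\sum_u\mu^2.$$
So (7) applies.

Otherwise $E=C\oplus C^\perp$. Then $\|\psi\|_C^4$ is the sum of the fourth powers of the singular values of the matrix $a(y',y'')$. If (9) fails, the largest singular value exceeds some $\varepsilon>0$ with probability bounded below along a subsequence.

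On that event let $\psi''$ be the field of type $C^\perp$ given by the corresponding unit singular vector. Off the event put $\psi''=0$. Set
$$\psi'(x,\ell')=\mathbb E_{\ell''}\,\psi(x,\ell',\ell'')\overline{\psi''(x,\ell'')}.$$
This is a field of type $C$ with $\mathbb E|\psi'|^2\gg1$. Both fields have bounded moments, since
$$|\psi'|\le\|\psi(x,\ell',\cdot)\|_2,\qquad |\psi''|\le\varepsilon^{-1}\|\psi(x,\cdot,\ell'')\|_2.$$

Choose independent uniform $\ell''_1,\ell''_2,\dots$. Apply Lemma 4 over $C$ to $\psi'$, the functions $\psi''_j=\psi''(\cdot,\ell''_j)$, and all the original function components with $\ell''$ frozen at $\ell''_j$. Write $\psi_j$ for the frozen copy of $\psi$. Each frozen copy of the system has the original slice.

The law of large numbers, with rates uniform in $n$, gives the following in the point law, with convergence in every finite $L^p$:
$$\psi'=\lim_t\mathbb E_{j\le t}\psi_j\overline{\psi''_j},\qquad \lim_t\mathbb E_{j\le t}|\psi''_j|^2\le1.$$
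In any system subordinate to the new slice, put $v=P_{|C|,n}\psi'$. Since $v\psi''_j\in\mathcal L_r(n)$,
$$\mathbb E\|v\|^2=\lim_t\mathbb E_{j\le t}\mathbb E\langle\psi_j,v\psi''_j\rangle\le\varepsilon_n^{1/2}\big(\mathbb E\|v\|^2\big)^{1/2}.$$
Thus $\psi'$ is $|C|$-null, contradicting the induction hypothesis. This proves (9).

**Step 3: $\psi$ is Gaussian.** If $2\mathfrak q=0$, the characters are real. In that case we treat the real and imaginary parts separately, and so assume that $\psi$ is real.

Consider a product of $t$ copies of $\psi$ or $\bar\psi$, with separate $\ell$-variables. It is a field on $A=E^t$, with the corresponding signed sum of quadratic forms. Let $M$ be its expectation against a bounded function $\Phi(\sigma)$, and let $A_0$ be the diagonal.

For a perfect matching $\pi$ of $[t]$, let $H_\pi$ consist of the tuples that are equal on matched pairs. Call $H_\pi$ standard if $H_\pi=H_\pi^\perp$. Put
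$$M_0=\mathbb E[\Phi(\sigma)\sigma^t]\sum_\pi1_{H_\pi^n},$$
where the sum is over matchings on whose group the quadratic form vanishes. These are all matchings if $2\mathfrak q=0$. Otherwise they are the matchings that pair $\psi$ with $\bar\psi$. Thus $M_0$ is the real or circular complex Gaussian moment formula.

To verify (V), let $H\supseteq A_0+H^\perp$ have a nonvanishing average. Fix $j\in[t]$. For $T\subseteq[t]\setminus\{j\}$ put
$$E_T=\{h_j:h\in H,\ h|_T=0\}.$$
Take complements $T^c$ within $[t]\setminus\{j\}$. Duality gives
$$E_T^\perp=\{h_j:h\in H^\perp,\ h|_{T^c}=0\}\subseteq E_{T^c}.$$
Two applications of Cauchy–Schwarz control the average by the box norm $\|\cdot\|_{E_T}$ of its $j$th factor. The other factors may first be truncated, by the moment bounds. So (9) forces every $E_T$ to be $0$ or $E$.

The family $\mathcal J=\{T:E_T=E\}$ is therefore closed under subsets and contains $T$ or $T^c$ for every $T$. No three of its members cover $[t]\setminus\{j\}$, since then three applications of Cauchy–Schwarz and (8) would make the average vanish. It follows that $\mathcal J$ is closed under unions. Hence it consists exactly of the sets omitting one particular index $j'$.

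Since $E_{\{j'\}}=0$ and $H$ contains the diagonal, $h_j=h_{j'}$ throughout $H$. Also $H$ contains every tuple supported on $\{j,j'\}$ with equal entries there. This holds for every $j$, so $H$ is a standard $H_\pi$. This proves (V).

If $M\ne M_0$, apply Lemma 7 to their difference. After averaging over $Z^n=H_\pi^n$, the function $M(ww')$ is an expected product of cross-correlations. Its Wiener norm on $A^n$ is therefore bounded, as is that of $M_0(ww')$. So $\Sigma=H_\pi$, and the quadratic form vanishes there. Both $\mathbb E_{h\in Z^n}M(wh)$ and $\mathbb E_{h\in Z^n}M_0(wh)$ then tend to $\mathbb E[\Phi(\sigma)\sigma^t]$, contradicting (3).

Hence, given $\sigma$, the coefficients $a(y)$ at level $n$ are independent centred Gaussians of variance $\sigma^2r^{-n}$.

**Step 4: making $\psi$ constant.** At level $k\ge2$, consider a second Gaussian law with independent coefficients. Give $a(0)$ variance $(1-1/k)\sigma^2$, and divide the remaining variance $\sigma^2/k$ equally among the other coefficients. Let $W_a$ be the density of this law with respect to the first, evaluated on cluster $a$. Put $W_a=1$ if $\sigma=0$.

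The value of the field at any point has the same distribution under both laws. Therefore, given $\sigma$ and the value at the current point, the $W_a$ are i.i.d. with mean 1. So $W_1$ is a weight.

Under the weighted law, $\mathbb E|\psi-a(0)|^2=\mathbb E\sigma^2/k$. In the subordinate system from Lemma 5, $\psi$ is therefore constant at each level. Constants lie in $\mathcal L_r(n)$, so nullity gives $\mathbb E|\psi|^2=0$. ∎

## 7. Finding a field

In this section $G$ is trivial, and $g$ is a real-valued system with $|g|\le1$. For a symmetric array $q\in\mathbb T^{\mathbb N\times\mathbb N}$, write $q(x)=\sum_{i\le j}q_{ij}x_{ij}$. Deletion and merging act on such arrays by $q\mapsto q(J\cdot J^{\mathsf T})$.

**Lemma 10.** There is a finite measure $\mathfrak m$ on these arrays, invariant under deletion and merging, such that
$$\mathbb E\,g(x)g(x')=\int e(q(x)-q(x'))\,d\mathfrak m(q)\quad\text{whenever }\operatorname{diag}x\ne\operatorname{diag}x'.$$

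*Proof.* We may rescale so that $\mathbb Eg^2=1$. Average the matrix $|\Omega_n|^{-1}\mathbb Eg(x)g(x')$ over permutations of $[n]$. The result $\rho_n$ is a *state*, meaning a positive semidefinite matrix of trace one, on $\bigotimes_{i\le j}\mathbb C^2$. These states are consistent under partial traces.

We first show that $\rho_n$ is a mixture of product states. Choose four positive $2\times2$ matrices that sum to the identity and span all $2\times2$ matrices. Measuring each tensor factor with them produces an exchangeable array of outcomes.

Let $h_t$ be the entropy of the outcomes within $[n-1]$, conditional on all other outcomes within $[n-1+t]$. This is nonincreasing in $t$. Now condition on the outcomes within $[n+t]$ that are not within $[n]$. For each $i\le n$, the conditional mutual information between the remaining outcomes involving $i$ and those not involving $i$ is at most $h_t-h_{t+1}$, which tends to zero.

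So the outcomes within $[n]$ are asymptotically conditionally independent. The map from states to outcome distributions is linear and injective, so the conditional states approach product states. Their mean is $\rho_n$, as required.

By compactness and (T2), after averaging out the edge variables, we can write
$$\rho_n=\mathbb E\bigotimes_{i\le j}\tfrac12\omega_{ij}.$$
Here $\frac12\omega_{ij}$ is a state depending only on $(\xi,\xi_i,\xi_j)$.

The diagonal of $\rho_n$ is the law of the uniform random graph. That law is ergodic, and its only graphon is the constant $1/2$. Thus, given $\xi$, the diagonal entries of $\omega_{ij}$ equal 1 for $i\ne j$, and have mean 1 for $i=j$. Positivity gives $|\omega_{ij}(1,0)|\le1$ in all cases. Call $\xi$ *pure* if equality holds almost surely for edges and loops. For pure $\xi$ we have $\omega_{ij}(a,a')=e((a-a')q_{ij})$ for an exchangeable array $q$.

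Replace vertex $i$ by a block $\alpha_i$ of size $s_i$, and take the iterated Banach limit from Lemma 4. This recovers the original covariance of $g$, because randomly placed blocks become ordered. If $x_{ii}\ne x'_{ii}$, the contribution of an impure $\xi$ is bounded by
$$\mathbb E\Big[\prod_{v\le v'\in\alpha_i}|\omega_{vv'}(1,0)|\ \Big|\ \xi\Big],$$
which tends to zero as $s_i\to\infty$. The pure values of $\xi$ give the required invariant measure. ∎

For finite $\alpha$, put
$$\lambda_\alpha(q)=\lim_t\mathbb E_{j\le t}\,e\Big(q_{jj}+\sum_{i\in\alpha}q_{ij}\Big),\qquad\lambda=\lambda_\varnothing.$$
These limits exist by (T1).

**Lemma 11.** On $\{\lambda\ne0\}$, the measure $\mathfrak m$ is a mixture of laws of arrays
$$q_{ii}=\mathfrak q(y_i),\qquad q_{ij}=b(y_i,y_j)\quad(i\ne j),$$
where the $y_i$ are independent and uniform in a nondegenerate quadratic group $E$. For such an array,
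$$|\lambda|=|E|^{-1/2},\qquad \lambda_\alpha=\lambda\,e\Big(-\mathfrak q\Big(\sum_{i\in\alpha}y_i\Big)\Big).\tag{10}$$

*Proof.* We use the following fact. A random sequence in a compact metrisable abelian group, invariant in law under deleting terms and summing adjacent terms, is conditionally i.i.d. with Haar law on a closed subgroup. Indeed, let $z$ be a Fourier coefficient of its directing measure. Then $\mathbb Ez^a\bar z^{a'}$ is independent of $a,a'\ge1$. So $\mathbb E|z|^2|1-z|^2=0$, and $z\in\{0,1\}$.

Extend $q$ to a second copy $\mathbb N'$ of $\mathbb N$, placed after the first. Put $y_i=(q_{ij})_{j\in\mathbb N'}$. The $y_i$ are conditionally independent with Haar law on a compact group $E$.

Apply the same fact to $(\sum_iv_iq_{ij})_{j>m}$, for $v\in\mathbb Z^m$. This sequence is identically zero if $\sum v_iy_i=0$. Otherwise its exponential has mean zero.

If $E$ is infinite, the partial sums of the $y_i$ are distinct. Bessel's inequality then gives $\sum_i|\lambda_{[i]}|^2\le1$. Merging $[i]$ with a late vertex gives
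$$\int_{|E|=\infty}|\lambda|^2\,d\mathfrak m=\int_{|E|=\infty}\bar\lambda\,e(q(K_{[i]}))\,\lambda_{[i]}\,d\mathfrak m\longrightarrow0.$$

So we may assume $E$ is finite. By merging, $\sum_{i\in\alpha}q_{ij}=0$ whenever $\sum_{i\in\alpha}y_i=0$ and $\min\alpha<j\notin\alpha$. For $j\ge2$, the restriction on $\min\alpha$ can be removed by adding a disjoint zero-sum set containing 1.

Every element of $E$ occurs infinitely often. Hence $q_{ij}$, for $i\ne j$, is an additive function of $y_i$. Symmetry, together with invariance under deleting vertex 1, gives $q_{ij}=b(y_i,y_j)$ for a symmetric bi-additive $b$. It is nondegenerate by the dichotomy for the sequences $\sum_iv_iq_{ij}$.

Finally, $(y_i,q_{ii})$ adds under merging in the compact group $E\times\mathbb T$ with law
$$(y,t)+(y',t')=(y+y',\ t+t'+b(y,y')).$$
So it has Haar law on a subgroup projecting onto $E$. If this subgroup meets $\mathbb T$ nontrivially, then $\lambda=0$. Otherwise it is the graph of a map $\mathfrak q$ as stated. Equation (10) follows by computing $|\mathbb E_ye(\mathfrak q(y))|^2$ and completing the square. ∎

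**Lemma 12.** Suppose $\mathfrak m$ gives positive mass to a type $E$ of order $r>1$. There are random fields $\psi_n$ of type $E$ with these properties.

1. Their moments are bounded, and $\mathbb E|\psi_n|^2$ is a positive constant.
2. They are approximated in $L^2$, uniformly in the level and the point, by fixed finite linear combinations of functions $g_n^\gamma$ from a countable family. For each $\ell$, the function $g_n^\gamma(\cdot,\ell)$ is an ordered pull-back of $g$.
3. $\mathbb E\|P_{r,n}\psi_n(\cdot,\ell)\|^2\to0$, uniformly in $\ell$.

*Proof.* Let $y_1^0,\dots,y_m^0$ list each element of $E$ four times. Consider the tuple $\boldsymbol\lambda=(\lambda_\alpha)_{\alpha\subseteq[m]}$, and let $\boldsymbol\lambda^0$ be its value when $y_i=y_i^0$ for $i\le m$.

This value determines the quadratic group and its first $m$ labels up to isomorphism. Indeed, (10) determines the order $r$, the values $\mathfrak q(y_i)$, and the pairings $b(y_i,y_j)$ for $i\ne j$. By nondegeneracy, any relation $y_i=y_{i'}$ or $y_i+y_{i'}=y_{i''}$ implies the same relation for $y^0$. Since the orders agree, $y_i\mapsto y_i^0$ is an isomorphism.

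For a monomial $\lambda_{\alpha_1}\cdots\lambda_{\alpha_t}$ with $t\ge1$, add $t$ new looped vertices to a graph $x$, joining the $j$th to $\alpha_j$. Average $g$ over the choices of new vertices in a long interval beyond $x$. By Lemma 10 these averages converge in $L^2$. Extending linearly, each polynomial $p$ without constant term gives a function $g_p$ such that
$$\mathbb E\,g_p(x)\overline{g_p(x')}=\int|p(\boldsymbol\lambda)|^2e(q(x)-q(x'))\,d\mathfrak m.$$
Moreover, $|g_p|$ is at most the sum of the moduli of the coefficients of $p$.

For small $\varepsilon>0$, the tuple $\boldsymbol\lambda$ takes finitely many values on $\{|\lambda|>\varepsilon\}$. Choose $p$ equal to 1 at $\boldsymbol\lambda^0$ and zero at the other such values. Put $p_t=(\lambda/\lambda^0)^tp$. Successive differences of $g_{p_t}$ have $L^2$-norm $O((\varepsilon\sqrt r)^t)$ and $L^\infty$-norm $O(r^{t/2})$. Their $L^s$-norms are therefore
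$$O\big((\varepsilon^{2/s}\sqrt r)^t\big)\qquad(2\le s<\infty).$$
The $L^2$-limit is independent of small $\varepsilon$, so it has all moments.

Define $\psi_n(x,\ell)$ by evaluating this limit as follows. Place $x$ on the vertices $m+1,\dots,m+n$, and join $m+j$ to one chosen vertex $i\le m$ with $y_i^0=\ell_j$. Stationarity makes the approximations uniform, which gives property 2.

The covariance of $\psi_n$ is a positive constant times that of $\chi_y(x)e(b(y,\ell))$ with uniform $y\in E^n$. So $\psi_n$ is almost surely a field, and property 1 holds.

For property 3, we need $\mathbb E_y\|P_{r,n}\chi_y\|^2\to0$. Call $y$ *balanced* if each element of $E$ occurs at least $n/(2r)$ times. Almost all $y$ are balanced. The inner product $|\langle\chi_y,\chi_{y'}\rangle|$ decays exponentially in the number of pairs with $b(y_i,y_j)\ne b(y'_i,y'_j)$.

Suppose $y$ is balanced and there are fewer than $n^{3/2}$ such pairs. By nondegeneracy, the values of $(y_i,y'_i)$ occurring more than $2n^{3/4}$ times form the graph of a bijection. This leaves $e^{o(n)}$ possibilities for $y'$. Hence the Gram matrix of the balanced characters has norm $e^{o(n)}$. Since $\dim\mathcal L_r(n)=O((r-1)^n)$,
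$$\mathbb E_y\|P_{r,n}\chi_y\|^2\le o(1)+e^{o(n)}\big((r-1)/r\big)^n\longrightarrow0.\qquad∎$$

## 8. Proof of Theorem 1

Suppose the theorem fails for some $\delta>0$. Applying Lemma 4 to indicators of counterexamples gives a $\{0,1\}$-valued system $f$ with
$$\mathbb Ef\ge\delta,\qquad f(0)f(K_{\{1\}})=0\quad\text{almost surely.}\tag{11}$$
The systems satisfying (11) form a compact set that is closed under subordination. Put
$$d_r(f)=\sup_n\mathbb E\|f-P_{r,n}f\|^2.$$
Each $d_r$ is lower semicontinuous. Choose $f$ satisfying (11) that minimises $\sum_{r\ge2}2^{-r}d_r(f)$.

Apply §7 to $g=f-\mathbb Ef$. Then
$$\int\lambda\,d\mathfrak m=\mathbb E\,g(K_{\{1\}})g(0)=-(\mathbb Ef)^2<0.$$
The trivial quadratic group has $\lambda=1$. So some type $E$ of order $r>1$ has positive mass. Take $\psi_n$ and $g_n^\gamma$ from Lemma 12, and put
$$f_n^\gamma=g_n^\gamma+\mathbb Ef,\qquad v_{s,n}^\gamma(\cdot,\ell)=P_{s,n}f_n^\gamma(\cdot,\ell)\quad(s\ge2).$$

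Apply Lemma 4 to all these functions together. The slice of each $f^\gamma$ has the law of $f$, since this holds for every fixed $\ell$ before the limit. Moreover, $v_s^\gamma(\cdot,\ell)$ lies in $\mathcal L_s(n)$ at every level, and
$$\mathbb E|f^\gamma-v_s^\gamma|^2\le d_s(f).$$

In any system subordinate to the joint slice, $f^\gamma$ still satisfies (11), and
$$d_s(f^\gamma)\le\mathbb E|f^\gamma-v_s^\gamma|^2\le d_s(f)\qquad(s\ge2).$$
By the choice of $f$, all these inequalities are equalities. Pythagoras' theorem gives
$$\mathbb E\|P_{r,n}(f^\gamma-v_r^\gamma)\|^2=d_r(f^\gamma)-\mathbb E\|f^\gamma-P_{r,n}f^\gamma\|^2\longrightarrow0.$$
Thus every $f^\gamma-v_r^\gamma$ is $r$-null.

Apply $1-P_{r,n}$ to the approximations in Lemma 12(2), and use Lemma 12(3). This shows that $\psi$ lies in the closed linear span of the functions $f^\gamma-v_r^\gamma$. Hence $\psi$ is $r$-null. But it is a nonzero field of type $E$ with all moments, contradicting Proposition 9. ∎

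## 9. Proofs of the corollaries

**Corollary 2.** Choose $k$ for which Theorem 1 holds at density $\delta/2$. Pick $k$ random disjoint pairs of vertices in $[n]$. Fill all entries not internal to their union uniformly at random, and on the union place the blow-up of $x\in\Omega_k$. For part 1, omit the loops.

By the planting estimate in Lemma 4, the result is asymptotically uniform for each $x$. So some choice pulls the family back to a subset of $\Omega_k$ of density at least $\delta/2$. Theorem 1 gives the required pair. ∎

**Corollary 3.** Choose $n$ for which Theorem 1 holds at density $\delta/2$. Let $(Y_x)_{x\in\Omega_n}$ be any sets of measure at least $\delta$. Points forming a set of measure at least $\delta/2$ belong to at least a proportion $\delta/2$ of the $Y_x$. Therefore
$$\sum_{x,\alpha}\mu(Y_x\cap Y_{x+K_\alpha})\ge\delta/2,\tag{12}$$
where the sum is over $\alpha\ne\varnothing$ with $x,x+K_\alpha\in\Omega_n$. Put $c=\delta/(2^{n+1}|\Omega_n|)$. Taking $Y_x=\prod_{i\le j}T_{ij}^{x_{ij}}Y$ proves part 1.

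For part 2, take group elements $g_1,\dots,g_n$, write $[a,b]=a^{-1}b^{-1}ab$, and put
$$\gamma(x)=\prod_i g_i^{2x_{ii}}\prod_{i<j}[g_j,g_i]^{x_{ij}},\qquad Y_x=T_{\gamma(x)}Y.$$
Products are taken in increasing order. Since commutators are central,
$$\gamma(x)^{-1}\gamma(x+K_\alpha)=\Big(\prod_{i\in\alpha}h_i^{-1}g_ih_i\Big)^2,\qquad h_i=\prod_{j>i}g_j^{2x_{jj}}.$$
The word being squared has the form $a\,g_{\min\alpha}\,b$, where $a$ and $b$ involve only variables of larger index.

By [BR], the limit $\Lambda=\lim_N\mathbb E_{g\in F_N}\mu(Y\cap T_g^2Y)$ exists and is the same for all left Følner sequences. These include $(aF_Nb)$ for fixed $a,b$. Take Følner limits in (12), first in $g_1$, then in $g_2$, and so on. Every term has iterated limit $\Lambda$. Hence $\Lambda\ge c$. ∎
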